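\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[top=35truemm,bottom=35truemm,left=30truemm,right=30truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tl}[1]{\widetilde{#1}}
\newcommand{\pair}[1]{\langle #1 \rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
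\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[On the unitary spectra of homogeneous spaces]
{On the unitary spectra of homogeneous spaces of $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a symplectic or split odd special orthogonal group over a $p$-adic field,
and let $H$ be a reductive subgroup.
We prove that every irreducible representation in the support of $L^2(H \bs G)$ is of Arthur type,
and we determine its Arthur $\SL_2$.
For every spherical $H$, we prove the conjecture of Sakellaridis and Venkatesh
on the support of the Plancherel measure.
We also prove Clozel's conjecture on restriction, induction and tensor products
for $A$-packets whose $\SL_2$ is principal in a Levi subgroup.
No unproved case of the Ramanujan conjecture is assumed.
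\end{abstract}

\tableofcontents

\section{Introduction}
A basic reason to study the unitary dual of a group $G$ is harmonic analysis.
The spaces $L^2(H \bs G)$, restrictions and tensor products
are all direct integrals of irreducible unitary representations,
and one wants to know which representations occur in them.
Let $F$ be a $p$-adic field, and let $G_n$ be either $\Sp_{2n}$ or the split $\SO_{2n+1}$.
The unitary dual of $G_n(F)$ contains the representations \emph{of Arthur type},
namely the members of Arthur's local $A$-packets \cite{Ar}.
It also contains much more.
Atobe \cite{At} computed the socles and the first reducibility points of
\[
\Pi_s = \tau|\cdot|^s \rtimes \pi_A,
\]
where $\tau$ is a unitary Speh representation and $\pi_A$ is of Arthur type,
and obtained many complementary series in this way.
For later work on the unitary dual, see \cite{AM, HJLLZ, Lo}.
\vskip 10pt

Two conjectures predict that harmonic analysis sees only the representations of Arthur type.
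\begin{itemize}
\item
Clozel \cite{C1, C2} conjectured that restriction, induction and tensor products preserve Arthur type,
and that the Arthur $\SL_2$ of the result is determined by that of the input.
\item
Sakellaridis and Venkatesh \cite[Conjecture 1.3.1]{SV} attached a dual group $\widehat{G}_X$ to a spherical variety $X$.
They conjectured that $L^2(X(F))$ is supported on the $A$-packets of parameters
which factor through $\widehat{G}_X \times \SL_2(\C)$.
\end{itemize}
Among the known results are the following.
\begin{itemize}
\item
Using the method of Burger--Sarnak \cite{BS},
Clozel deduced his predictions from Arthur's conjectures, which include the generalized Ramanujan conjecture.
Under the same hypotheses, \cite[Section 16.3]{SV} identifies the $\SL_2$ for spherical varieties.
\item
Venkatesh \cite{V} proved the assertion on the $\SL_2$ for general linear groups,
and Lapid--Rogawski \cite{LR} treated unramified representations of split groups.
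\item
Sakellaridis \cite{Sa} studied the unramified spectrum of spherical varieties.
\item
Gan--Gomez \cite{GG} decomposed $L^2(X(F))$ for several varieties of low rank by the theta correspondence.
Beuzart-Plessis \cite{BP} settled the case of $\GL_n(F) \bs \GL_n(E)$.
\end{itemize}
\vskip 10pt

In this paper, we treat all reductive subgroups of $G = G_n$.
For a standard Levi subgroup $L$, let $\iota_L \colon \SL_2(\C) \to \widehat{G}$ be the principal $\SL_2$ of $\widehat{L}$.
We say that an $A$-parameter is \emph{of type $L$} if its restriction to the second $\SL_2(\C)$ is conjugate to $\iota_L$.
Let $\Irr_L(G)$ be the union of the $A$-packets of type $L$.
We write $V_\lambda$ for the algebraic representation of highest weight $\lambda$.
Our main result is the following.

\begin{thm}\label{main}
Let $H$ be a connected reductive subgroup of $G = G_n$ defined over $F$.
Let $L$ be the standard Levi subgroup whose simple roots are those orthogonal to
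every $\lambda$ with $V_\lambda^H \neq 0$.
Let $\pi$ be an irreducible representation in the support of $L^2(H(F) \bs G(F))$.
\begin{enumerate}
\item
The representation $\pi$ belongs to $\Irr_L(G)$. (See Section \ref{s.type}.)
\item
If $X = H \bs G$ is spherical, then $\pi \in \Pi_\psi$ for an $A$-parameter of the form
\[
\psi(w,g_1,g_2) = \phi(w,g_1)\,\iota_L(g_2),
\qquad
\phi \colon W_F \times \SL_2(\C) \to \widehat{G}_X \ \text{ tempered}.
\]
(See Section \ref{s.sph}.)
\end{enumerate}
\end{thm}

Here $\widehat{G}_X$ is regarded as a subgroup of $\widehat{G}$.
It is listed in Table \ref{table}; for its relation with the group of \cite{SV}, see Remark \ref{lift}.
The set $X(F)$ is a finite union of orbits, and the theorem applies to each of them.
Hence (2) proves the conjecture of Sakellaridis--Venkatesh for all these varieties.
It covers, for instance, all $F$-forms of
$(\Sp_{2p} \times \Sp_{2n-2p}) \bs \Sp_{2n}$ and of $\GL_n \bs \SO_{2n+1}$.
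To our knowledge, these two families had been treated only in low rank.
\vskip 10pt

Part (1) is the case $G' = 1$ of the next theorem.

\begin{thm}\label{general}
Let $H \subset G = G_n$ be connected reductive,
and let $H \to G'$ be a homomorphism over $F$ to a product $G'$ of split symplectic and odd special orthogonal groups.
Let $L'$ be a standard Levi subgroup of $G'$.
Let $L \subset G$ be the standard Levi subgroup whose simple roots are those orthogonal to
every $\lambda$ such that $(V_\lambda \otimes V_{\lambda'})^H \neq 0$ for some dominant character $\lambda'$ of $L'$.
Then for every $\pi' \in \Irr_{L'}(G')$, we have
\[
\supp\, \Ind_{H(F)}^{G(F)}\bigl(\pi'|_{H(F)}\bigr) \subset \Irr_L(G).
\]
\end{thm}

Taking $H = G$, $H = G'$, or $H = G$ diagonally in $G' = G \times G$,
we obtain Clozel's conjecture for restriction, induction and tensor products
of representations whose $\SL_2$ is principal in a Levi subgroup.
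The type of the result is read off from the branching of finite-dimensional representations.

\begin{cor}[Corollary \ref{conseq}]
None of these supports contains a constituent of $\Pi_s$ with $s \in \R \setminus \frac{1}{2}\Z$.
If $L$ is a torus, then the support is tempered.
\end{cor}

Like \cite{At}, this paper takes Arthur's classification as given.
See \cite{AGIKMS} for the status of the results on which it rests.
We do not determine the Plancherel density or the multiplicities.
Nor do we treat non-reductive $H$, or an $\SL_2$ that is not principal in a Levi subgroup.
\vskip 10pt

The global strategy is that of Burger--Sarnak, Clozel, Venkatesh and \cite[Section 16.3]{SV}.
We carry it out on global forms which are compact at all archimedean places.
For these forms, the required cases of the Ramanujan conjecture are theorems, and Galois representations exist.
The archimedean weight bounds the Arthur $\SL_2$ from above.
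A volume estimate at an auxiliary finite place, in the spirit of Benoist--Kobayashi \cite{BK}, bounds it from below.
For $\GL_n \bs \SO_{2n+1}$, the $\SL_2$ is trivial and says nothing about $\widehat{G}_X$.
In that case we show that the Galois representations are reducible by studying their monodromy groups.
\vskip 10pt

The plan of the paper is as follows.
Section \ref{s.A} concerns limits of representations of Arthur type.
In Section \ref{s.def}, we develop the global tools.
Theorem \ref{general} is proved in Section \ref{s.type}, and Theorem \ref{main} (2) in Section \ref{s.sph}.
Section \ref{s.ex} contains consequences and examples.
\vskip 10pt

\noindent
\textbf{Notation.}
We identify the weights and coweights of $G_n$ with $\Z^n$, equipped with the standard inner product.
Every $V_\lambda$ is self-dual.
Let $\rho_L$ be half the sum of the positive roots of $L$.
If $L_1 \subsetneq L$, then $\rho_L - \rho_{L_1}$ is non-zero and orthogonal to $\rho_{L_1}$, so that
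\begin{equation}\label{norm}
\|\rho_{L_1}\| < \|\rho_L\|.
\end{equation}
The Satake parameter of an unramified representation $\pi$ is the product of a compact element and $q^{\nu(\pi)}$,
where $q$ is the order of the residue field and $\nu(\pi) \in \R^n$ is defined up to the Weyl group.
\par

Unitary duals carry the Fell topology, and $\prec$ denotes weak containment.
The \emph{support} $\supp\,\Pi$ is the set of irreducible $\pi$ with $\pi \prec \Pi$.
The support of a direct sum of irreducible representations is the closure of the set of summands.
Pull-back, unitary induction and outer tensor products preserve $\prec$ (see \cite{Fe}).

\section{Representations of Arthur type}\label{s.A}
In this section, we show that the sets appearing in our theorems are closed.

\subsection{$A$-packets}
An \emph{$A$-parameter} for $G = G_n$ is an admissible homomorphism
\[
\psi \colon W_F \times \SL_2(\C) \times \SL_2(\C) \to \widehat{G}
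\]
which is bounded on $W_F$.
It is determined up to conjugacy by its composite with the standard representation of $\widehat{G}$.
Let $S_b$ be the $b$-dimensional irreducible representation of $\SL_2(\C)$.
We write $\psi = \bigoplus_b \phi_b \boxtimes S_b$, where each $\phi_b$ is a tempered representation of $W_F \times \SL_2(\C)$.
For $L = \GL_{b_1} \times \dots \times \GL_{b_r} \times G_m$, we have
\[
\iota_L = S_{b_1}^{\oplus 2} \oplus \dots \oplus S_{b_r}^{\oplus 2} \oplus S_{b_0},
\]
where $b_0 = 2m+1$ if $G$ is symplectic, and $b_0 = 2m$ if $G$ is orthogonal.
\par

The $A$-packet $\Pi_\psi$ is a finite set of irreducible unitary representations, stable under the adjoint group.
It comes with a map $\pi \mapsto \pair{\cdot,\pi}$ to the characters of the component group $\Sc_\psi$.
For an $A$-parameter $\xi$ of a general linear group, let $\tau_\xi$ be the corresponding product of unitary Speh representations.
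Set $d_w = \mathrm{diag}(|w|^{1/2}, |w|^{-1/2})$ for $w \in W_F$.
We use the following known facts.

\begin{prop}\label{known}
\begin{enumerate}
\item
\emph{(\cite[Section 2.4]{Ar}, \cite[Propositions 4.1, 4.2]{At})}
If $\psi = \xi \oplus \psi_0 \oplus \xi^\vee$, then $\Pi_\psi$ consists of
the irreducible summands of $\tau_\xi \rtimes \pi_0$ for $\pi_0 \in \Pi_{\psi_0}$.
\item
\emph{(\cite[Section 4]{Moe})}
If $\pi \in \Pi_\psi$ has $L$-parameter $\phi_\pi$,
then $w \mapsto \phi_\pi(w,d_w)$ and $w \mapsto \psi(w,d_w,d_w)$ are equivalent.
This representation is the extended cuspidal support of $\pi$.
In particular, the restriction of $\psi$ to inertia depends only on the Bernstein component of $\pi$.
\item
\emph{(\cite[Section 6]{Moe}; see also \cite[Lemma 4.1.1]{T1})}
If $\pi \in \Pi_\psi$ is unramified, then $\psi$ is trivial on inertia and on the first $\SL_2(\C)$,
and the Satake parameter of $\pi$ is $\psi(\mathrm{Fr},1,d_{\mathrm{Fr}})$.
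In particular, $\nu(\pi) = \rho_L$ if $\psi$ is of type $L$.
\item
\emph{(\cite[Section 7.1]{Ar}, \cite{AGIKMS})}
If $\psi$ is trivial on the first $\SL_2(\C)$, then $\Pi_\psi \to \widehat{\Sc_\psi}$ is bijective.
\end{enumerate}
\end{prop}

\subsection{Limits}

\begin{defi}
A sequence of parameters $\psi_j$ \emph{converges} to $\psi$ if there are $\psi_0, \xi_1, \dots, \xi_r$
and real numbers $t_{j,i}$ tending to $0$ as $j \to \infty$ such that
\[
\psi_j = \xi^{(j)} \oplus \psi_0 \oplus \xi^{(j)\vee},
\qquad
\xi^{(j)} = \bigoplus_{i} \xi_i|\cdot|^{\sqrt{-1}\,t_{j,i}},
\]
and $\psi = \xi \oplus \psi_0 \oplus \xi^\vee$ with $\xi = \bigoplus_i \xi_i$.
\end{defi}

\begin{lem}\label{limit}
\begin{enumerate}
\item
If $\psi_j$ converges to $\psi$ and $\pi \in \Pi_\psi$,
then every neighborhood of $\pi$ meets $\Pi_{\psi_j}$ for all large $j$.
\item
If $\pi_j \in \Pi_{\psi_j}$ converges to $\pi$,
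then a subsequence of $\psi_j$ converges to some $\psi$ with $\pi \in \Pi_\psi$.
\item
Assertion (2) also holds for tempered parameters of quasi-split even special orthogonal groups.
\end{enumerate}
\end{lem}
\begin{proof}
For $\pi_0 \in \Pi_{\psi_0}$, the representations $I_j = \tau_{\xi^{(j)}} \rtimes \pi_0$ and $I = \tau_\xi \rtimes \pi_0$
act on the same space in the compact picture.
The matrix coefficients and the character of $I_j$ converge to those of $I$.
Hence $I$ is weakly contained in the sum of any infinite subfamily of the $I_j$.
Together with Proposition \ref{known} (1), this gives (1).
\par

For (2), we may assume that all $\pi_j$ lie in the Bernstein component of $\pi$.
By Proposition \ref{known} (2), the irreducible summands of the $\psi_j$ lie in
finitely many orbits of the compact group of unitary unramified characters.
Each orbit has only finitely many self-dual members.
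Write $\psi_j = \xi^{(j)} \oplus \psi_{j,0} \oplus \xi^{(j)\vee}$, where $\psi_{j,0}$ collects the self-dual summands.
After passing to a subsequence, $\psi_{j,0} = \psi_0$ is constant, $\psi_j$ converges to some $\psi$,
and $\pi_j \subset I_j$ for a fixed $\pi_0$.
Suppose that $\pi$ is not a summand of $I$.
Then some $f$ in the Hecke algebra satisfies $I(f) = 0$ and $\pi(f) \neq 0$.
But
\[
\|\pi(f)\|^2 \leq \liminf_j \|\pi_j(f)\|^2 \leq \lim_j \mathrm{tr}\, I_j(f^* f) = 0,
\]
a contradiction. Hence $\pi \in \Pi_\psi$.
\par

For (3), write each $\pi_j$ as a summand of a representation induced from a discrete series of a Levi subgroup.
By Harish-Chandra's finiteness theorem, a Bernstein component involves only finitely many such data up to unramified twist.
The same argument then applies.
\end{proof}

Let $D \subset \widehat{G}$ be a reductive subgroup commuting with $\iota_L$.
Let $\Irr_{L,D}(G)$ be the union of the packets $\Pi_{\phi \cdot \iota_L}$,
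where $\phi \colon W_F \times \SL_2(\C) \to D$ is tempered.
When $D$ is the full centralizer of $\iota_L$, this is $\Irr_L(G)$.

\begin{cor}\label{closed}
The set $\Irr_{L,D}(G)$ is closed in the unitary dual.
\end{cor}
\begin{proof}
Let $\pi_j \in \Pi_{\phi_j \cdot \iota_L}$ converge to $\pi$.
By Lemma \ref{limit}, we may assume that $\phi_j \cdot \iota_L$ converges to $\psi$ with $\pi \in \Pi_\psi$.
All $\phi_j$ are then trivial on a fixed open normal subgroup $I'$ of the inertia group $I_F$.
Conjugate them so that $\phi_j(W_F \times \mathrm{SU}(2))$ lies in a fixed maximal compact subgroup of $D$.
There are only finitely many conjugacy classes of homomorphisms from $I_F/I' \times \mathrm{SU}(2)$ to this group.
So we may assume that these restrictions agree and that $\phi_j(\mathrm{Fr})$ converges.
The limit is a tempered parameter $\phi$ with values in $D$, and $\phi \cdot \iota_L$ has the same character as $\psi$.
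\end{proof}

\section{Definite groups}\label{s.def}
In this section, $k$ is a totally real number field with ring of ad\`eles $\A$.
A \emph{definite classical group} is a special orthogonal group, or an inner form of a symplectic group, over $k$
which is compact at all real places and quasi-split at all finite places.
For any connected reductive $\dot{H}$ compact at the real places,
an \emph{automorphic representation} means an irreducible summand of $L^2([\dot{H}])$,
where $[\dot{H}] = \dot{H}(k) \bs \dot{H}(\A)$ has volume $1$.
It has \emph{weight} $\lambda$ if all its real components are $V_\lambda$.

\subsection{Parameters and Galois representations}
We rely on two deep theorems.

\begin{thm}[Arthur \cite{Ar}, Ta\"{\i}bi \cite{T2}]\label{AT}
Let $\dot{G}$ be a definite classical group.
\begin{enumerate}
\item
An automorphic representation $\dot\pi$ of weight $\lambda$ has a discrete parameter $\dot\psi = \boxplus_i \tau_i[b_i]$,
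where the $\tau_i$ are self-dual cuspidal representations of general linear groups.
We have $\dot\pi_u \in \Pi_{\dot\psi_u}$ for every finite place $u$.
At each real place, the eigenvalues of $\lambda + \rho_G$ in the standard representation of the dual group
are the union of the \emph{strings}
\[
\Bigl\{c + \tfrac{b_i-1}{2},\ c + \tfrac{b_i-3}{2},\ \dots,\ c - \tfrac{b_i-1}{2}\Bigr\},
\]
where $c$ runs over the entries of the infinitesimal character of $\tau_i$.
\item
Let $\dot{G}$ be a form of $G_n$, and let $\dot\psi$ be a discrete parameter with this property at the real places.
Then there is a character $\varepsilon$ of $\Sc_{\dot\psi}$ with the following property.
If $\pi_u \in \Pi_{\dot\psi_u}$ are almost all unramified and $\prod_{u < \infty} \pair{\cdot,\pi_u}$ restricts to $\varepsilon$,
then $\bigotimes_u \pi_u$ is the finite part of an automorphic representation of weight $\lambda$.
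\end{enumerate}
\end{thm}

For even orthogonal groups, (1) is understood up to the outer automorphism.
In (2), the real components of $\dot\psi$ are Adams--Johnson parameters,
whose packets for the compact form consist of $V_\lambda$ alone.

\begin{thm}[{\cite[Theorem 2.1.1]{BLGGT}, \cite{Ca}, \cite{BC}}]\label{Gal}
Let $\tau$ be a self-dual cuspidal representation of $\GL_m(\A)$, and let $e \in \{0,\frac{1}{2}\}$.
Suppose that at each real place its infinitesimal character consists of $m$ distinct elements of $e + \Z$.
Then $\tau_u$ is tempered for every finite place $u$.
Moreover, for every prime $\ell$ and isomorphism $\overline{\Q}_\ell \cong \C$,
there is a semisimple $\ell$-adic representation $r_\tau$ of $\mathrm{Gal}(\bar{k}/k)$ such that:
\begin{itemize}
\item
at $u \nmid \ell$, its Frobenius-semisimple Weil--Deligne representation is that of $\tau_u|\cdot|^{e}$;
\item
it is Hodge--Tate, and its weights are the entries of the infinitesimal character, up to a shift depending only on $e$;
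\item
if $e = \frac{1}{2}$, it preserves a symplectic form up to the character corresponding to $|\cdot|$.
\end{itemize}
\end{thm}

\begin{cor}\label{upper}
Let $\dot\pi$ be as in Theorem \ref{AT} (1).
\begin{enumerate}
\item
If the eigenvalues of $\lambda + \rho_G$ are distinct, then $\dot\psi_u$ is bounded on the Weil group for every finite $u$.
If moreover no two of them differ by $1$, then all $b_i$ equal $1$ and $\dot\pi_u$ is tempered.
\item
If $\dot{G}$ is a form of $G_n$, there is a standard Levi subgroup $L_1$, whose simple roots are orthogonal to $\lambda$,
such that every $\dot\psi_u$ is an $A$-parameter of type $L_1$.
\end{enumerate}
\end{cor}
\begin{proof}
In (1), every $\tau_i$ satisfies the hypothesis of Theorem \ref{Gal}.
In (2), the eigenvalues are always distinct.
The strings partition them, and the partition is stable under $x \mapsto -x$.
A string containing $0$, or numbers of both signs, meets its negative and hence equals it.
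There is at most one such string.
The positive strings are intervals of consecutive coordinates of $\lambda + \rho_G$.
So the partition defines a standard Levi subgroup $L_1$ with $\iota_{L_1} = \bigoplus_i S_{b_i}^{\oplus \dim \tau_i}$.
Its simple roots satisfy $\pair{\lambda + \rho_G, \alpha^\vee} = 1$.
\end{proof}

\subsection{The Burger--Sarnak principle}
Let $\dot{G}$ be a product of definite classical groups.
Let $f \colon \dot{H} \to \dot{G}$ be a homomorphism from a connected reductive group compact at the real places.
Automorphic representations $\dot\pi$ of $\dot{G}$ and $\dot\sigma$ of $\dot{H}$ are \emph{linked}
if $\varphi \circ f$ is not orthogonal to $\dot\sigma$ for some smooth $\varphi \in \dot\pi$.
Then $\Hom_{\dot{H}(k_u)}(\dot\pi_u, \dot\sigma_u) \neq 0$ for every finite $u$.
We call $\dot\pi$ \emph{distinguished} if it is linked to the trivial representation.
\par

Let $\Sigma$ be a finite set of places containing the real ones.
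Write $G_\Sigma = \prod_{u \in \Sigma} \dot{G}(k_u)$, and similarly for $H_\Sigma$.
The next result is essentially due to \cite{BLS, BS, CU} (see also \cite{PS}).
We include a proof because we need to keep track of the linkage.

\begin{prop}\label{BS}
\begin{enumerate}
\item
If $f$ is a closed embedding, then $\Ind_{H_\Sigma}^{G_\Sigma} \dot\sigma_\Sigma \prec \bigoplus \dot\pi_\Sigma$,
the sum over the $\dot\pi$ linked to $\dot\sigma$.
\item
We have $\dot\pi_\Sigma \circ f \prec \bigoplus \dot\sigma_\Sigma$, the sum over the $\dot\sigma$ linked to $\dot\pi$.
\end{enumerate}
\end{prop}
\begin{proof}
(1)
Let $\Phi \colon G_\Sigma \to \dot\sigma$ be a smooth vector of the induced representation,
compactly supported modulo $H_\Sigma$, whose values are fixed by one compact open subgroup of $\dot{H}(\A^\Sigma)$.
For a small compact open $K \subset \dot{G}(\A^\Sigma)$, set
\[
\Phi_K(hg\kappa) = \Phi(g)(h)
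\qquad (h \in \dot{H}(\A),\ g \in G_\Sigma,\ \kappa \in K),
\]
and extend $\Phi_K$ by zero.
It has compact support in $\dot{H}(k) \bs \dot{G}(\A)$.
Let $P_K(x) = \sum_{\gamma \in \dot{H}(k) \bs \dot{G}(k)} \Phi_K(\gamma x)$.
By unfolding, $P_K$ is orthogonal to every $\dot\pi$ not linked to $\dot\sigma$, and for $g \in G_\Sigma$,
\[
\pair{R(g)P_K, P_K}
= \int_{\dot{H}(k) \bs \dot{G}(\A)} \Phi_K(xg) \sum_\gamma \overline{\Phi_K(\gamma x)}\, dx.
\]
Let $g$ range over a compact set.
Since $[\dot{H}]$ is compact, we may take $x \in \Omega\Omega'K$,
with fixed compact sets $\Omega \subset \dot{H}(\A)$ and $\Omega' \subset G_\Sigma$.
Let $o$ be the base point of the affine variety $\dot{H} \bs \dot{G}$.
If $\gamma$ contributes, then the rational point $o\gamma$ lies in a fixed compact set of adelic points, hence in a finite set.
Moreover, its component outside $\Sigma$ lies in $oK(\Omega^\Sigma)^{-1}$, and these compact sets shrink to $\{o\}$ with $K$.
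Hence only $\gamma = 1$ contributes when $K$ is small.
The integral is then a positive constant times $\pair{R(g)\Phi, \Phi}$. This proves (1).
\par

(2)
Let $\varphi \in \dot\pi$ be smooth.
For $h$ in a compact subset of $H_\Sigma$, consider $\Phi_h(x) = \varphi(xf(h))\overline{\varphi(x)}$.
These functions lie in the finite-dimensional space of functions on $[\dot{G}]$
of some fixed level with finitely many fixed archimedean types.
Let $K \subset \dot{G}(\A^\Sigma)$ be the part of this level outside $\Sigma$, and let $e_K$ be the average over $K$.
By weak approximation, the $\dot{G}(\A^\Sigma)$-invariant elements of $L^2([\dot{G}])$ are the constants.
By the mean ergodic theorem, convex combinations of the operators $e_K R(t)$, $t \in \dot{G}(\A^\Sigma)$,
approximate $\Phi \mapsto \int_{[\dot{G}]} \Phi$ on our finite-dimensional space.
They preserve this space, so the approximation is uniform on $[\dot{G}]$.
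Now integrate over $[\dot{H}]$.
We find that $\pair{R(f(h))\varphi, \varphi}$ is a uniform limit of averages of the matrix coefficients
\[
\pair{R(h)\varphi_t, \varphi_t}_{L^2([\dot{H}])},
\qquad
\varphi_t = (R(t)\varphi) \circ f.
\]
Each $\varphi_t$ has non-zero components only in representations linked to $\dot\pi$.
\end{proof}

The unitary dual of a compact group is discrete.
So in these approximations, the real components can be kept fixed.

\subsection{Globalization of groups}

\begin{lem}\label{globG}
Let $H \subset G \times G'$ be as in Theorem \ref{general}.
There are a totally real field $k$ of even degree, a place $v$ with $k_v \cong F$,
and groups $\dot{H} \subset \dot{G} \times \dot{G}'$ over $k$ which localize at $v$ to the given ones,
such that $\dot{G}$ and the factors of $\dot{G}'$ are definite classical groups.
\end{lem}
\begin{proof}
Let $H_0$ be the split group over $\Q$ with the root datum of $H$.
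The standard representations of $G$ and of the factors of $G'$ restrict, over $\bar{F}$, to representations of $H_0$.
These are defined over $\Q$.
Each carries a non-degenerate invariant form of the required sign over $\bar{F}$, hence also over $\Q$.
Over $\bar{F}$, such a form is unique up to $H_0$-automorphisms.
So our groups are an $F$-form of a triple $H_0 \subset G_0 \times G'_0$ defined over $\Q$.
This triple also has a compact real form,
since a maximal compact subgroup of $H_0(\C)$ lies in one of $(G_0 \times G'_0)(\C)$.
\par

Let $A$ be the normalizer of $H_0$ in the adjoint group of $G_0 \times G'_0$.
Forms of the triple correspond to $A$-torsors.
Embed $A$ in some $\GL_N$ and set $Y = \GL_N/A$, a smooth geometrically connected variety.
By Hilbert's Theorem 90, every $A$-torsor over a field is the fiber of $\GL_N \to Y$ at a rational point.
Over a local field, the isomorphism class of the fiber is locally constant on $Y$.
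\par

Take a totally real field $k_0$ with a place $v_0$ whose completion is $F$.
We use Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{MB}:
given non-empty open sets of local points of $Y$ at finitely many places of $k_0$,
there are a finite extension $k_1/k_0$ in which these places split completely
and a point of $Y(k_1)$ all of whose localizations above them lie in the given sets.
Apply it to $v_0$ with the given form, and to the real places with the compact form.
We obtain a triple over a totally real field $k_1$,
compact at all real places and equal to the given one at a place $v$ above $v_0$.
\par

The factors of $\dot{G} \times \dot{G}'$ are non-split at only finitely many finite places, all different from $v$.
A non-split form of $G_m$ over a $p$-adic field splits over every quadratic extension.
So it suffices to pass to a totally real quadratic extension $k/k_1$
in which $v$ splits and these places do not.
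\end{proof}

\subsection{Globalization of representations}

\begin{prop}\label{globR}
Suppose that $[k:\Q]$ is even, and let $\dot{G}$ be a definite form of $G_n$.
Let $\lambda$ be a dominant weight orthogonal to the simple roots of $L$ and to no other simple root.
Let $S$ be a finite set of finite places, and let $\pi_u \in \Irr_L(\dot{G}_{k_u})$ for $u \in S$.
Then $\bigotimes_{u \in S} \pi_u$ is a limit of $S$-components of automorphic representations of weight $\lambda$.
\end{prop}
\begin{proof}
Let $m_b$ be the multiplicity of $S_b$ in $\iota_L$.
At most one $m_b$ is odd, and exactly one is odd if $G_n$ is symplectic.
Choose $\psi_u = \bigoplus_b \phi_{u,b} \boxtimes S_b$ of type $L$ with $\pi_u \in \Pi_{\psi_u}$.
Whether $\phi_{u,b}$ is orthogonal or symplectic depends only on $b$, and we call $b$ orthogonal or symplectic accordingly.
Fix a finite place $u_0 \notin S$ and a parameter $\psi_{u_0}$ of type $L$
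in which each $\phi_{u_0,b}$ is a sum of distinct irreducible representations of the Weil group,
all of the sign prescribed by $b$.
Dihedral representations and one quadratic character suffice for this.
Set $S' = S \cup \{u_0\}$.
\par

For orthogonal $b$, choose a Hecke character $\eta_b$ with $\eta_b^2 = 1$ and $\eta_{b,u} = \det \phi_{u,b}$ for $u \in S'$.
If $m_b$ is even, we take $\eta_b$ non-trivial and equal to $\mathrm{sgn}^{m_b/2}$ at the real places.
If $G_n$ is symplectic, we define the character with $m_b$ odd by $\prod_b \eta_b = 1$.
Set $\eta'_b = \eta_b$ if $m_b$ is odd, and $\eta'_b = 1$ otherwise.
\par

Let $\dot{G}_b$ be a definite classical group with dual group $\Sp_{m_b}(\C)$ or $\SO_{m_b}(\C)$, according to $b$,
and with discriminant character $\eta_b$ in the even orthogonal case.
Such a group exists.
In the even orthogonal case, we adjust the Hasse invariant at a finite place where $\eta_b$ is non-trivial.
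In the other cases, we use that the number of real places is even.
\par

The Levi subgroup $L$ partitions the eigenvalues of $\lambda + \rho_G$ into strings.
Let $C_b$ be the set of centers of the strings of length $b$.
It is the infinitesimal character of a finite-dimensional representation of $\dot{G}_b$,
and by the assumption on $\lambda$ its elements differ by more than $1$.
For $u \in S'$, choose a member of the tempered packet of $\dot{G}_b(k_u)$ with parameter $\phi_{u,b} \otimes \eta'_{b,u}$.
Tempered representations are weakly contained in the regular representation.
By Proposition \ref{BS} (1) for the trivial subgroup,
these members are simultaneously approximated by automorphic representations with infinitesimal character $C_b$.
By Corollary \ref{upper} (1), the approximating representations are everywhere tempered.
Let $\dot\phi_{j,b}$ be their parameters twisted by $\eta'_b$.
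By Lemma \ref{limit}, we may assume that $(\dot\phi_{j,b})_u$ converges to $\phi_{u,b}$ for $u \in S'$.
At $u_0$ the sequence is constant, because $\phi_{u_0,b}$ has no summand $\xi \oplus \xi^\vee$.
\par

Now $\dot\psi_j = \boxplus_b\, \dot\phi_{j,b}[b]$ is a discrete parameter for $\dot{G}$ to which Theorem \ref{AT} (2) applies.
At $u \in S$, Lemma \ref{limit} (1) gives members of its local packets converging to $\pi_u$.
At the finite places outside $S'$, choose any members, almost all unramified.
Since $\psi_{u_0}$ is multiplicity-free and of good parity, $\Sc_{\dot\psi_j} \to \Sc_{\psi_{u_0}}$ is injective.
By Proposition \ref{known} (4), we can choose the member at $u_0$ so that the product of all characters is $\varepsilon$.
\end{proof}

\section{Determination of the type}\label{s.type}
In this section, we prove Theorem \ref{general}.
Fix $k$, $v$ and $\dot{H} \subset \dot{G} \times \dot{G}'$ as in Lemma \ref{globG}.
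Write $G_u = \dot{G}(k_u)$, and similarly for the other groups.

\subsection{Approximation}
Let $P'$ be the standard parabolic subgroup with Levi component $L'$.
Over an extension of $k$ splitting $\dot{G}$ and $\dot{G}'$, consider the smooth variety
\[
Y = \bigl(([P',P'] \bs G') \times G\bigr)/H,
\qquad
h \cdot (y,g) = (yh^{-1}, hg),
\]
with $G$ acting on the right.
It is quasi-affine, since $[P',P'] \bs G'$ is quasi-affine and $H$ is reductive and acts freely on $G$.
Its ring of functions is
\[
\bigoplus_{\lambda,\lambda'} (V_\lambda \otimes V_{\lambda'})^H \otimes V_\lambda,
\]
where $\lambda'$ runs over the dominant characters of $L'$.
This ring is a domain, so the pairs $(\lambda,\lambda')$ which occur form a monoid.
Every $\lambda'$ occurs in some pair, because $H$ embeds in $G$.
Adding finitely many pairs, we obtain one such that the simple roots orthogonal to $\lambda$ are exactly those of $L$,
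and those orthogonal to $\lambda'$ are exactly those of $L'$.
We fix this pair.
\par

For a finite place $u$, let $\ZZ_u$ be the closure of the union of
the sets $\supp\,\Ind_{H_u}^{G_u}(\pi')$ for $\pi' \in \Irr_{L'}(\dot{G}'_{k_u})$.

\begin{lem}\label{approx}
Let $S$ be a finite set of finite places, and let $\pi_u \in \ZZ_u$ for $u \in S$.
Then $\pi_S = \bigotimes_{u \in S} \pi_u$ is a limit of $S$-components of automorphic representations of $\dot{G}$ of weight $\lambda$.
If $G' = 1$, these can be taken distinguished.
\end{lem}
\begin{proof}
We may assume that $\pi_u \prec \Ind_{H_u}^{G_u}(\pi'_u)$ with $\pi'_u \in \Irr_{L'}$.
Let $\Sigma$ be the union of $S$ and the real places.
At each real place, $V_\lambda$ occurs in the representation induced from the restriction of $V_{\lambda'}$.
Writing $V_\lambda$ also for the product over the real places, we have
\[
V_\lambda \otimes \pi_S
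\prec \Ind_{H_\Sigma}^{G_\Sigma}(V_{\lambda'} \otimes \pi'_S)
\prec \Ind_{H_\Sigma}^{G_\Sigma} L^2([\dot{G}'])
\prec \Ind_{H_\Sigma}^{G_\Sigma} L^2([\dot{H}])
\prec L^2([\dot{G}]).
\]
The last three steps are Proposition \ref{globR}, Proposition \ref{BS} (2) and Proposition \ref{BS} (1).
If $G' = 1$, apply Proposition \ref{BS} (1) directly to the trivial representation.
\end{proof}

\subsection{An auxiliary place}
By Corollary \ref{upper}, automorphic representations of weight $\lambda$ have types $L_1 \subset L$.
The next lemma allows us to force equality.

\begin{lem}\label{lower}
There are a finite place $w \neq v$ and an unramified $\pi_w \in \ZZ_w$ with $\|\nu(\pi_w)\| = \|\rho_L\|$.
\end{lem}
\begin{proof}
We use the local structure theorem for quasi-affine varieties (\cite{BLV}, \cite[Sections 2, 3]{Kn}).
It gives a parabolic subgroup $LU$ of $G$ and an $L$-stable subvariety $Z \subset Y$, on which $[L,L]$ acts trivially,
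such that the action map $Z \times U \to Y$ is an open immersion.
Fix $z \in Z$ and a preimage of $z$ in $G' \times G$.
Let $k'$ be a finite extension of $k$ over which the groups split and all these data are defined.
Choose $w \neq v$ which splits completely in $k'$, so that $k' \subset k_w$.
\par

The set
\[
\mathcal{Y} = \bigl(([P',P'](k_w) \bs G'_w) \times G_w\bigr)/H_w
\]
is open in $Y(k_w)$, contains $z$, and carries an invariant measure.
We have $L^2(\mathcal{Y}) = \Ind_{H_w}^{G_w} L^2([P',P'](k_w) \bs G'_w)$.
The inducing representation is a direct integral of representations
induced from unitary characters $\chi_i \circ \det$ of the general linear factors of $L'$.
By Proposition \ref{known} (1), their summands lie in $\Irr_{L'}$.
Hence $\supp\, L^2(\mathcal{Y}) \subset \ZZ_w$.
\par

By Lemma \ref{approx}, Corollary \ref{upper} (2) and Corollary \ref{closed},
we have $\ZZ_w \subset \bigcup_{L_1 \subset L} \Irr_{L_1}$.
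So every unramified member of $\ZZ_w$ has $\nu = \rho_{L_1}$ for some $L_1 \subset L$.
Let $K$ be the standard hyperspecial subgroup of $G_w$.
Non-zero $K$-fixed vectors exist in $L^2(\mathcal{Y})$,
so its support has unramified members.
Let $\beta$ be the maximum of $\|\nu\|$ over them.
Then $\beta \leq \|\rho_L\|$, and it remains to show the opposite inequality.
We may assume that $\rho_L \neq 0$.
\par

Let $\mu$ be a cocharacter of $[L,L]$ which is a positive multiple of $\rho_L$, and let $\mu^+$ be its dominant conjugate.
Set $a = \mu(\varpi)$ for a uniformizer $\varpi$ of $k_w$.
Let $Z_0$ be a compact open neighborhood of $z$ in $Z(k_w)$,
and let $\mathfrak{u}_0 \subset \mathrm{Lie}(U)(k_w)$ be a lattice spanned by root vectors.
Take them so small that $C = Z_0 \exp(\mathfrak{u}_0)$ lies in $\mathcal{Y}$.
Since $a$ fixes $Z$ pointwise,
\[
z' \exp(y)\, a^j = z' \exp(\mathrm{Ad}(a^{-j})y).
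\]
On $C$, the invariant measure is comparable to a product measure.
Hence the set of $x \in C$ with $xa^j \in C$ has volume $\gg q^{-jd}$ for $j \geq 0$,
where $d$ is the sum of the positive weights of $\mu$ on $\mathrm{Lie}(U)$.
The sum of all the weights is zero, because $\mu$ takes values in $[L,L]$.
Therefore
\[
d = \frac{1}{2} \sum_{\alpha \text{ in } U} |\pair{\alpha,\mu}|
= \pair{\rho_G, \mu^+} - \pair{\rho_L, \mu}
= \pair{\rho_G, \mu^+} - \|\rho_L\|\,\|\mu\|.
\]
So the characteristic function $\Phi$ of $CK$ satisfies
\begin{equation}\label{low}
\pair{R(a^j)\Phi, \Phi} \gg q^{\,j\|\rho_L\|\|\mu\| - j\pair{\rho_G,\mu^+}}.
\end{equation}

On the other hand, $\Phi$ is $K$-fixed.
So this matrix coefficient is an integral of the spherical functions $\omega_\pi$ of unramified $\pi$ in the support,
against a finite positive measure.
The Iwasawa projection of $Ka^j$ lies in the convex hull of the Weyl orbit of $j\mu$.
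Harish-Chandra's integral formula and his estimate for the function $\Xi$ therefore give, for some $N$,
\[
|\omega_\pi(a^j)| \leq q^{\,j\beta\|\mu\|}\, \Xi(a^j)
\ll (1+j)^N q^{\,j\beta\|\mu\| - j\pair{\rho_G,\mu^+}}.
\]
Comparing with \eqref{low} as $j \to \infty$, we get $\beta \geq \|\rho_L\|$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

\begin{prop}\label{key}
Every $\pi \in \ZZ_v$ is a limit of $v$-components of automorphic representations $\dot\pi_j$ of $\dot{G}$
whose parameters are of type $L$.
If $G' = 1$, the $\dot\pi_j$ can be taken distinguished.
\end{prop}
\begin{proof}
Take $w$ and $\pi_w$ as in Lemma \ref{lower}.
By Lemma \ref{approx}, there are $\dot\pi_j$ of weight $\lambda$
with $\dot\pi_{j,v} \to \pi$ and $\dot\pi_{j,w} \to \pi_w$.
By Corollary \ref{upper} (2), the parameter of $\dot\pi_j$ has the same type $L_j \subset L$ at $v$ and at $w$.
For large $j$, the representation $\dot\pi_{j,w}$ is unramified, and its Satake parameter tends to that of $\pi_w$.
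By Proposition \ref{known} (3), $\|\rho_{L_j}\|$ tends to $\|\rho_L\|$.
By \eqref{norm}, we have $L_j = L$ for large $j$.
\end{proof}

Proposition \ref{key} and Corollary \ref{closed} give $\ZZ_v \subset \Irr_L(G)$.
This proves Theorem \ref{general}, and hence Theorem \ref{main} (1).

\section{Spherical varieties}\label{s.sph}
In this section, we prove Theorem \ref{main} (2).
The connected reductive spherical subgroups of $G_n$ over $\bar{F}$, and the weights $\lambda$ with $V_\lambda^H \neq 0$,
were determined by Kr\"amer \cite{Kr}.
They are listed in Table \ref{table}, together with the dual groups (see \cite{KS}).
In the last column, $\phi_m$ and $\phi'_m$ denote tempered parameters of dimension $m$
with values in the corresponding factors of $\widehat{G}_X$.

\begin{table}[ht]
\caption{Reductive spherical subgroups}\label{table}
\footnotesize
\renewcommand{\arraystretch}{1.35}
\setlength{\tabcolsep}{3pt}
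\begin{tabular}{c|c|c|c|c|c}
 & $G$ & $H$ & $\lambda$ & $\widehat{G}_X$ & $\psi$ \\ \hline
(a) & $\Sp_{2n}$ & $\Sp_{2p} \times \Sp_{2n-2p}$ & $(a_1,a_1,\dots,a_p,a_p,0,\dots,0)$
& $\Sp_{2p}$ & $\phi_{2p} \boxtimes S_2 \oplus \one \boxtimes S_{2n-4p+1}$ \\
(b) & $\Sp_{2n}$ & $\GL_n$ & $(2a_1,\dots,2a_n)$ & $\SO_{2n+1}$ & $\phi_{2n+1}$ \\
(c) & $\Sp_{2n}$ & $\GL_1 \times \Sp_{2n-2}$ & $(a_1,a_2,0,\dots,0)$ & $\SO_4$ & $\phi_4 \oplus \one \boxtimes S_{2n-3}$ \\
(d) & $\SO_{2n+1}$ & $\SO_p \times \SO_{2n+1-p}$ & $(a_1,\dots,a_p,0,\dots,0)$
& $\Sp_{2p}$ & $\phi_{2p} \oplus \one \boxtimes S_{2n-2p}$ \\
(e) & $\SO_{2n+1}$ & $\GL_n$ & all & $\Sp_{2m} \times \Sp_{2n-2m}$ & $\phi_{2m} \oplus \phi'_{2n-2m}$ \\
(f) & $\SO_7$ & $\mathrm{G}_2$ & $(a,a,a)$ & $\Sp_2$ & $\phi_2 \boxtimes S_3$ \\
(g) & $\SO_9$ & $\Spin_7$ & $(a_1,a_2,a_2,a_2)$ & $\Sp_2 \times \Sp_2$ & $\phi_2 \oplus \phi'_2 \boxtimes S_3$
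\end{tabular}

\medskip
Here $2p \leq n$ in (a), $p \leq n$ in (d), $n \geq 2$ in (c) and (e), and $m = \lceil n/2 \rceil$.\\
In (c) and (d), the $a_i$ all have the same parity. In (f), $\mathrm{G}_2$ is the exceptional group.
\end{table}

Fix $\pi$ in the support of $L^2(H(F) \bs G(F))$, and a globalization $\dot{H} \subset \dot{G}$ as in Lemma \ref{globG}.
We must show that $\pi \in \Irr_{L,\widehat{G}_X}(G)$. By Corollary \ref{closed}, this set is closed.
\par

Let $\widehat{A}_X$ be the subtorus of $\widehat{G}$ generated by the weights $\lambda$ with $V_\lambda^H \neq 0$,
regarded as cocharacters.
We need the following theorem, which holds for every split group $G$ and spherical $X = H \bs G$ with $H$ reductive.

\begin{thm}[{Sakellaridis \cite[Theorem 1.2.1]{Sa}}]\label{Sak}
If an irreducible unramified representation of $G(F)$ has a non-zero $H(F)$-invariant linear form,
then its Satake parameter is conjugate to an element of $q^{\rho_G}\widehat{A}_X$.
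\end{thm}

\subsection{The cases governed by the type}
In (a), (b), (f), (g), and in (d) with $p = n$, the group $\widehat{G}_X$ is the full centralizer of $\iota_L$.
So the assertion is Theorem \ref{main} (1).
\par

Consider (d) with $p < n$, and (c) with $n \geq 3$. Set $p = 2$ in the latter case.
Let $b = 2n-2p$ in (d), and $b = 2n-3$ in (c).
By Proposition \ref{key}, $\pi$ is a limit of $v$-components of distinguished representations $\dot\pi$ with parameters
\[
\dot\phi[1] \boxplus \chi[b],
\]
where $\chi$ is a Hecke character with $\chi^2 = 1$ and $\dot\phi$ is tempered at all finite places.
The torus $\widehat{A}_X$ involves only the first $p$ coordinates, and the $(p+1)$-st coordinate of $\rho_G$ is $(b-1)/2$.
By Theorem \ref{Sak}, the Satake parameter of $\dot\pi_u$ has the eigenvalue $q_u^{(b-1)/2}$ for almost all $u$.
Its only eigenvalue of this absolute value is $\chi_u(\varpi_u)q_u^{(b-1)/2}$.
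Hence $\chi_u = 1$ for almost all $u$, and so $\chi = 1$.
In (c), it follows also that $\det \dot\phi_v = 1$.
Thus $\dot\pi_v \in \Irr_{L,\widehat{G}_X}(G)$, and the same holds for $\pi$.

\subsection{The case of $\GL_n \subset \SO_{2n+1}$}\label{s.GL}
We now treat (e).
We use the classical identity $\GL_n \bs \SO_{2n+1} = \GL_{n+1} \bs \SO_{2n+2}$.
Kobayashi \cite{Ko} used it to construct discrete series for the real forms.
\par

Write $\dot{G} = \SO(W)$.
Then $W = ke \perp W_1$, where $W_1$ is a hermitian space over a CM extension $E/k$, and $\dot{H} = \mathrm{U}(W_1)$.
Extend $ke$ to a hermitian line $Ee$, and set
\[
\tl{W} = Ee \perp W_1,
\qquad
\tl{G} = \SO(\tl{W}),
\qquad
\tl{H} = \mathrm{U}(\tl{W}).
\]
At a finite place, $\tl{W}$ has Witt index at least $n$, since $W$ does.
So $\tl{G}$ is a definite classical group. It is split at the places which split in $E$.
By Witt's theorem, $\tl{H}_v$ acts transitively on the vectors of a given non-zero length.
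Hence $\tl{G}_v = \tl{H}_v G_v$. Also $\tl{H}_v \cap G_v = H_v$, and therefore
\begin{equation}\label{same}
L^2(H_v \bs G_v) \cong L^2(\tl{H}_v \bs \tl{G}_v)|_{G_v}.
\end{equation}

Choose a dominant weight $\lambda$ of $G$ such that $\lambda + \rho_G = (x_1,\dots,x_n)$ satisfies
$x_i > 3x_{i+1}$ and $x_n \geq 3/2$.
Then the numbers $\pm x_i$ differ by more than $1$, and contain no arithmetic progression of length three.
Set
\[
\tl\lambda = (\lambda_1,\lambda_1,\lambda_3,\lambda_3,\dots,\lambda_{2m-1},\lambda_{2m-1}),
\]
followed by one zero if $n$ is even.
Up to the sign of the last coordinate, the weights of this shape are those having $\tl{H}$-fixed vectors.
By the interlacing rule, $V_\lambda$ occurs in the restriction of $V_{\tl\lambda}$.
\par

Apply \eqref{same}, then Proposition \ref{BS} (1) to $\tl{H} \subset \tl{G}$,
and then Proposition \ref{BS} (2) to $\dot{G} \subset \tl{G}$.
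We find that $\pi$ is a limit of $v$-components of automorphic representations $\dot\pi$ of weight $\lambda$,
each linked to a distinguished automorphic representation $\tl\pi$ of $\tl{G}$ of weight $\tl\lambda$.
Fix such a pair.
By Corollary \ref{upper} (1), $\dot\pi$ is tempered at all finite places.
Let $r$ be the sum of the Galois representations attached to the constituents of its parameter,
for a prime $\ell$ not below $v$.

\begin{prop}\label{reducible}
The representation $r$ is the orthogonal sum of two symplectic subrepresentations of dimensions $2m$ and $2n-2m$.
\end{prop}
\begin{proof}
We proceed in three steps.
\par

\emph{Step 1: the parameter of $\tl\pi$.}
No three eigenvalues of $\tl\lambda + \rho_{\tl{G}}$ are consecutive integers.
So the parameter of $\tl\pi$ has the form $\phi'[2] \boxplus \phi''[1]$,
where $\phi'$ and $\phi''$ are isobaric sums of self-dual cuspidal representations.
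Let $u$ be a place split in $E$ at which everything is unramified, and write $q = q_u$.
By Theorem \ref{Sak}, the Satake eigenvalues of $\tl\pi_u$ consist of pairs $\{tq^{1/2}, tq^{-1/2}\}$,
together with $\{1,1\}$ if $n$ is even.
The eigenvalues coming from $\phi'[2]$ also form such pairs.
Hence, in the group ring $\Z[\C^\times]$, the class of the eigenvalues of $\phi''_u$, minus $2[1]$ if $n$ is even,
is a multiple of $[q^{1/2}] + [q^{-1/2}]$.
A non-zero multiple involves two elements whose ratio is a positive power of $q$.
This is impossible, since by the Jacquet--Shalika bound all absolute values involved lie strictly between $q^{-1/2}$ and $q^{1/2}$.
Therefore $\dim \phi'' \in \{0,2\}$ and $\dim \phi' = 2m$.
\par

The infinitesimal character of $\phi'$ consists of $2m$ distinct elements of $\frac{1}{2} + \Z$.
So Theorem \ref{Gal} applies to its constituents, and gives a symplectic Galois representation $r'$ of dimension $2m$.
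\par

\emph{Step 2: comparison of Frobenius eigenvalues.}
Let $u$ be as above.
We claim that every Satake eigenvalue of $\phi'_u$ is a Satake eigenvalue of $\dot\pi_u$.
This is an instance of the relevance condition of \cite{GGP}, and we prove it directly.
Write the eigenvalue as $\chi(\varpi_u)$ with $\chi$ unramified and unitary.
By Step 1, $\tl\pi_u$ is a summand of a representation $I = (\chi \circ \det) \rtimes \pi_0$
induced from the stabilizer of an isotropic plane in $\tl{W}_u$.
By the linkage, $\Hom_{G_u}(I, \dot\pi_u) \neq 0$.
The group $G_u$ has finitely many orbits on the isotropic planes $\mathcal{P}$.
They filter $I|_{G_u}$, and $\dot\pi_u$ is a quotient of one of the graded pieces.
\begin{itemize}
\item
If $\mathcal{P} \subset W_u$, the piece is parabolically induced from $(\chi|\cdot|^c \circ \det) \boxtimes \xi$,
with $c \in \R$ and $\xi$ smooth.
\item
Otherwise, $\mathcal{P} \cap W_u$ is an isotropic line $\mathcal{L}$.
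Its stabilizer in $G_u$ is a parabolic subgroup $(\GL_1 \times G_{n-1})N$, which contains the stabilizer of $\mathcal{P}$.
The normal subgroup $\GL_1 N$ acts trivially on $\mathcal{L}^\perp/\mathcal{L}$, computed in $\tl{W}_u$.
So it stabilizes $\mathcal{P}$, and acts trivially on $\mathcal{P}/\mathcal{L}$ and on $\mathcal{P}^\perp/\mathcal{P}$.
Hence the piece is parabolically induced from $\chi|\cdot|^c \boxtimes \xi$, with $c \in \R$ and $\xi$ smooth.
\end{itemize}
By second adjointness, the cuspidal support of $\dot\pi_u$ contains, up to inversion,
both of $\chi|\cdot|^{c \pm 1/2}$ in the first case, and $\chi|\cdot|^c$ in the second.
Since $\dot\pi_u$ is tempered and unramified, we are in the second case and $c = 0$.
This proves the claim.
\par

\emph{Step 3: the monodromy group.}
Let $\Gamma$ be the Zariski closure of the image of $r \oplus r'$. It is reductive.
Let $T$ be a maximal torus of $\Gamma^\circ$.
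By Step 2 and the Chebotarev density theorem for $E$,
the characteristic polynomial of $r'(\gamma)$ divides the $2m$-th power of that of $r(\gamma)$ for all $\gamma \in \Gamma^\circ$.
So every $T$-weight of $r'$ is a $T$-weight of $r$.
\par

The Hodge--Tate cocharacter takes values in $\Gamma^\circ$ (see \cite{Se}), and can be conjugated into $T$.
Its weights on $r'$ are distinct. Its weights on $r$ are the $\pm x_i$, up to a common shift.
It follows that the set $\Lambda'$ of $T$-weights of $r'$ has $2m$ elements.
It also follows that the $T$-weights of $r$ are distinct and contain no arithmetic progression of length three.
\par

Let $r_1 \subset r$ be the sum of the weight spaces with weights in $\Lambda'$. It has dimension $2m$.
The set $\Lambda'$ is stable under $N_\Gamma(T)$, so $r_1$ is too.
Let $\alpha$ be a root of $\Gamma^\circ$, and let $\mu \in \Lambda'$.
The $\alpha$-string of weights of $r$ through $\mu$ has length at most two.
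So it is $\{\mu, s_\alpha\mu\}$, which lies in $\Lambda'$.
Hence the root subgroup of $\alpha$ preserves $r_1$.
Since $\Gamma$ is generated by $N_\Gamma(T)$ and the root subgroups, $r_1$ is a subrepresentation.
\par

Finally, $r$ and $r'$ have the same symplectic multiplier $\kappa$.
So $\Lambda'$ is stable under $\mu \mapsto \kappa - \mu$, and $r_1$ is non-degenerate.
Thus $r = r_1 \perp r_1^\perp$.
\end{proof}

Restrict this decomposition to the Weil group at $v$.
By the local-global compatibility in Theorem \ref{Gal},
the parameter of $\dot\pi_v$ is a sum of two tempered symplectic representations of dimensions $2m$ and $2n-2m$.
So $\dot\pi_v \in \Irr_{L,\widehat{G}_X}(G)$, and the same holds for $\pi$.

\subsection{The case of $\GL_1 \times \Sp_2 \subset \Sp_4$}
It remains to treat (c) for $n = 2$.
The image $\bar{H}$ of $H$ under $\Sp_4 \to \SO_5$ is as in (e), and $H$ is its full preimage.
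So $H(F) \bs \Sp_4(F)$ is open in $\bar{H}(F) \bs \SO_5(F)$.
Hence $\pi$ is weakly contained in the pull-back of the $L^2$-space of the latter.
\par

Apply Section \ref{s.GL} to $\bar{H} \subset \SO_5$, and then Proposition \ref{BS} (2) to $\Spin(W) \to \SO(W)$.
We find that $\pi$ is a limit of $v$-components of automorphic representations $\dot\sigma$ of $\Spin(W)$,
each linked to some $\dot\pi$ as in Proposition \ref{reducible}.
The infinitesimal character of $\dot\sigma$ is $(x_1+x_2, x_1-x_2)$.
So $\dot\sigma$ is tempered at all finite places by Corollary \ref{upper} (1).
At almost all places, its Satake parameter is the image of that of $\dot\pi$ under $\Sp_4(\C) \to \SO_5(\C)$.
By the Chebotarev density theorem, its Galois representation is
\[
\one \oplus (r_1 \otimes r_1^\perp \otimes \kappa^{-1}),
\]
and the second summand takes values in $\SO_4$.
By Theorem \ref{Gal}, the parameter of $\dot\sigma_v$ factors through $\SO_4(\C)$.
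Corollary \ref{closed} now completes the proof of Theorem \ref{main}.

\begin{rem}\label{lift}
In \cite{SV}, varieties with spherical roots of type N are excluded.
These are (b) with $n \geq 2$ and (d) with $p \geq 2$.
For the other varieties, the dual group of \cite{SV} maps onto the group in Table \ref{table}.
This map is an isomorphism, except in (c) and in (b) with $n = 1$, where it is the spin cover.
\par

In these two cases the parameter lifts.
Indeed, $H$ contains the center of $\Sp_{2n}$, so $\pi$ has trivial central character.
By \cite{La} and \cite{De}, this means that $\phi_\pi$ lifts to $\Spin_{2n+1}(\C)$.
By Proposition \ref{known} (2), the restrictions of $\phi_\pi$ and $\psi$ to $W_F$
differ by commuting factors of the form $w \mapsto |w|^h$ with $h$ in the Lie algebra, and these always lift.
Since $\SL_2(\C)$ is simply connected, $\psi$ lifts.
Thus Theorem \ref{main} (2) gives the statement of \cite[Conjecture 1.3.1]{SV} in all the cases where it is formulated.
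\end{rem}

\section{Consequences and examples}\label{s.ex}
In this section, we return to the representations $\Pi_s$ and compute some types.

\subsection{Consequences}

\begin{cor}\label{conseq}
Let $\pi$ belong to one of the supports in Theorems \ref{main} and \ref{general},
and let $\psi$ be a parameter with $\pi \in \Pi_\psi$ provided by these theorems.
\begin{enumerate}
\item
The representation $\pi$ is not a constituent of $\tau|\cdot|^s \rtimes \pi_A$ for any $s \in \R \setminus \frac{1}{2}\Z$.
\item
If $L$ is a torus, then $\pi$ is tempered.
\item
If $\pi$ is tempered, then its $L$-parameter is $(w,g) \mapsto \psi(w,g,g)$.
\end{enumerate}
\end{cor}
\begin{proof}
By Proposition \ref{known} (2), all exponents in the cuspidal support of $\pi$ lie in $\frac{1}{2}\Z$. This gives (1).
If $L$ is a torus, then $\psi$ is tempered, which gives (2).
A tempered parameter $\phi$ is determined by $w \mapsto \phi(w,d_w)$, so (3) also follows from Proposition \ref{known} (2).
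\end{proof}

\subsection{Examples}
We describe a type by the partition given by $\iota_L$.

\begin{ex}
Consider restriction from $G_n$ to $G_{n-1}$.
The representation $V_\lambda$ occurs in $V_{\lambda'}$ if and only if
$\lambda'_i \geq \lambda_i \geq \lambda'_{i+2}$ for all $i$, where $\lambda'_{n+1} = 0$.
So a block of $b > 2$ equal entries of $\lambda'$ forces a block of $b-2$ equal entries of $\lambda$,
and $m \geq 1$ final zeros force $m-1$ final zeros.
Let $\pi' \in \Irr_{L'}(G_n)$.
By Theorem \ref{general}, the restriction of $\pi'$ is supported on representations of Arthur type.
Their partition is obtained from that of $\pi'$ by keeping the parts $b > 2$, replacing each by $b-2$,
and completing with parts equal to $1$.
In particular, the restriction is tempered if no part exceeds $3$.
\end{ex}

\begin{ex}
Let $H = G_m \subset G_n$. This subgroup is not spherical when $1 \leq m < n$.
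Iterating the rule above, $V_\lambda^H \neq 0$ if and only if $\lambda$ has at most $2(n-m)$ non-zero entries.
Hence $L^2(G_m(F) \bs G_n(F))$ is tempered if $2m \leq n$.
Otherwise, it is supported on $\Irr_L(G_n)$ with $L = \GL_1^{2(n-m)} \times G_{2m-n}$.
\end{ex}

\begin{ex}
Let $E/F$ be a quadratic extension, and consider $\Sp_{2p}(E) \subset \Sp_{4p}(F)$.
This is a form of (a) with $n = 2p$.
So $L^2(\Sp_{2p}(E) \bs \Sp_{4p}(F))$ is supported on the packets of the parameters
$\phi \boxtimes S_2 \oplus \one$, where $\phi$ is tempered and symplectic of dimension $2p$.
Write $\phi = \bigoplus_i \sigma_i \boxtimes S_{a_i}$ with $\sigma_i$ irreducible representations of $W_F$.
By Corollary \ref{conseq} (3), a tempered representation in this support has $L$-parameter
\[
\one \oplus \bigoplus_i \sigma_i \boxtimes (S_{a_i-1} \oplus S_{a_i+1})
\]
for some such $\phi$.
\end{ex}

\end{document}
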